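\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\PP}{{\bf P}}
\newcommand{\CC}{{\bf C}}
\newcommand{\ZZ}{{\bf Z}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\spn}[1]{\langle #1\rangle}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Syzygies of multiple points in $\PP^2$]{Syzygies of Multiple Points in $\PP^2$ via Elliptic Degenerations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Z\subset\PP^2$ consist of $n\ge 36$ general points of the same multiplicity $m$. We prove that $Z$ imposes the largest possible number of conditions on the sections of both $\mc O(d)$ and $\Omega^1(d)$, for all $d$ and $m$. This determines the minimal free resolution of the ideal of $Z$, and proves Harbourne's resolution conjecture for $n\ge36$ and every multiplicity.
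\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix positive integers $n$ and $m$, and let $Z\subset \PP^2$ be the union of $n$ general points of multiplicity $m$. This scheme has length
$$N=n\,\frac{m(m+1)}2 .$$
Let $I\subset R=\CC[x_0,x_1,x_2]$ be its homogeneous ideal. The interpolation problem asks for the dimension of each $I_d$. A finer problem is to find the generators of $I$ and the relations among them. If $\Omega$ denotes the cotangent bundle of $\PP^2$, the Euler sequence gives
\begin{equation}\label{eq_euler}
H^0(\Omega(d+1)\otimes\mc I_Z)=\ker\,(I_d\otimes R_1\to I_{d+1}),
\end{equation}
so the finer problem is an interpolation problem of rank two. The expected answers are as follows. Part (a) is the homogeneous case of the Harbourne--Hirschowitz conjecture, and part (b) is Harbourne's resolution conjecture.

\medskip
{\bf Conjecture (\cite{Ha}, \cite{HHF}, \cite{HR}).} {\it Let $n\ge10$. For every $d\ge0$:

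(a) $\dim I_d=\max\{0,\binom{d+2}2-N\}$;

(b) the multiplication map $I_d\otimes R_1\to I_{d+1}$ has maximal rank.}
\medskip

Part (a) has been proved for $m\le 42$ (\cite{CM2}, \cite{Du}), for $n$ a square (see \cite{Ev2}) and for $n\ge 4m^2$ (\cite{Ro}). Its asymptotic consequence, Nagata's conjecture, was recently proved in \cite{OAI}; see also \cite{Te}. Part (b) has been proved for $m\le3$ (\cite{GM}, \cite{Id}, \cite{GI}), for even squares $n$ when $m$ is large compared with $n$, and for some further families of pairs $(n,m)$ (\cite{HHF}, \cite{HR}).

Petrakiev \cite{Pe} approached the interpolation problem by deforming the plane to the normal cone of a cubic $C$. Let $\mc L$ be the line bundle on the blown-up plane with $H^0(\mc L)=I_d$. His main theorem bounds $h^0(\mc L)$ from above by $h^0(\mc L(-\mu C))$, computed with at least ten of the points on $C$, whenever $\mu>0$ and $\chi(\mc L(-\mu C))\ge\chi(\mc L)$.

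For $n\ge36$ points of equal multiplicity we replace this bound by an exact formula, and extend the formula to rank two (Theorem \ref{thm_main}). As a consequence, {\it both parts of the conjecture hold for all $n\ge36$ and all $m$}.

In Section \ref{sec_basic} we degenerate $H^0(\Omega(d))$ to a direct sum of two spaces of monomials. The essential point is to make their dimensions differ by at most one. In Section \ref{sec_main} we show that $Z$ imposes the expected number of conditions on each summand, by letting the points collide in groups of two, three and four. Section \ref{sec_app} gives the resolution of $I$.

\begin{remark}
The passage from the normal cone of a cubic to a triangle of monomials, through limits of theta functions, is the main idea of \cite{OAI}. We follow its presentation in \cite{Te}, where the triangle is also sorted by the lengths of its slices. Collisions of four equal points were used by \'Evain \cite{Ev1}, and the shape of the limit of three points is related to the generic initial ideals of \cite{Ma}. Lemma \ref{lem_trans} combines the transversality argument of Ciliberto and Miranda \cite{CM1} with an induction as in Rado's theorem \cite{Ra}. The use of \eqref{eq_euler} for multiple points appears in \cite{Id}. We prove all that we need from these sources.
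\end{remark}

\begin{remark}
We do not prove the conjecture for $10\le n\le35$. The obstacle is explained in Example \ref{ex_limit}.
\end{remark}

\subsubsection*{Notation and Conventions}
We work over $\CC$. Our results concern generic ranks of matrices defined over ${\bf Q}$, so they hold over any algebraically closed field of characteristic $0$. We write $t_+=\max\{t,0\}$. For a finite set $S\subset\ZZ^2$, we denote by $\spn S$ the span of the monomials $x^iy^j$ with $(i,j)\in S$. A {\it row} of $S$ is obtained by fixing $j$, and a {\it column} by fixing $i$.

Let $V$ be a finite-dimensional space of holomorphic maps from a connected open subset of $\CC^2$ to $\CC^s$. For $n$ distinct points, consider the subspace of maps that vanish to order at least $m$ at each of them. Let $h(V)$ be the least dimension of this subspace. It is attained outside a proper analytic set of configurations. Hence $h(V)$ is unaffected by shrinking the domain, by changing coordinates, and by multiplying $V$ by an invertible holomorphic matrix. We always have $h(V)\ge(\dim V-sN)_+$, and we say that $V$ has {\it maximal rank} if equality holds.

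We write $V\rightsquigarrow V'$ if $\dim V=\dim V'$ and $h(V)\le h(V')$. This relation is transitive. If bases of spaces $V_k$ converge locally uniformly to a basis of $V'$, then $V_k\rightsquigarrow V'$ for large $k$, by semicontinuity of rank. Spaces of sections of vector bundles are treated by means of a local frame.

\section{Basic construction}\label{sec_basic}

Let $\sigma$ be a real number. Call a finite set $S\subset\ZZ\times\ZZ_{\ge0}$ {\it $\sigma$-triangular} if there are real numbers $\beta,\ell$ such that every point of $S$ satisfies
\begin{equation}\label{eq_triangle}
\sigma j\ \le\ i-\beta\ \le\ (\sigma-9)j+\ell,
\end{equation}
and every point of $\ZZ\times\ZZ_{\ge0}$ satisfying both inequalities strictly belongs to $S$.

\begin{lemma}\label{lem_constr}
Fix an integer $d$ and a real number $\sigma$.

i) $H^0(\mc O(d))\rightsquigarrow\spn S$ for some $\sigma$-triangular set $S$.

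ii) $H^0(\Omega(d))\rightsquigarrow\spn{S_0}\oplus\spn{S_1}$, where $|S_0|$ and $|S_1|$ differ by at most one, and each $S_\epsilon$ is obtained from a $\sigma$-triangular set by deleting at most one point.
\end{lemma}

\begin{proof}
Let $\mc E$ be $\mc O$ or $\Omega$, and let $s$ be its rank. We may assume that $H^0(\mc E(d))\neq0$.

\medskip
{\it Step 1: the normal cone.} Let $C=\{F=0\}$ be a smooth cubic. Filter $H^0(\mc E(d))$ by the subspaces $F^jH^0(\mc E(d-3j))$. The $j$-th quotient is the image $V_j$ of the restriction map
$$H^0(\mc E(d-3j))\longrightarrow \widetilde V_j:=H^0(C,\mc E(d-3j)|_C).$$
The cokernel embeds in $H^1(\mc E(d-3j-3))$. Therefore $V_j=\widetilde V_j$, except when $\mc E=\Omega$ and $d-3j=3$. In that case $V_j$ is a hyperplane in $\widetilde V_j$, because $h^1(\Omega)=1$ and $h^1(\Omega(3))=0$.

Near a point of $C$, choose a coordinate $x$ on $C$ and frames of $\mc O_C(1)$ and $\mc E|_C$, and extend them to a neighbourhood in $\PP^2$. Let $y$ be the local expression of $F$. A section $F^jg$ then reads $y^jg(x,y)$. Replace $y$ by $\delta y$, divide by $\delta^j$, and let $\delta\to0$. Applied to a basis adapted to the filtration, this gives
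$$H^0(\mc E(d))\rightsquigarrow W:=\bigoplus_{j\ge0}y^jV_j\ \subset\ \widetilde W:=\bigoplus_{j\ge0}y^j\widetilde V_j .$$

{\it Step 2: theta functions.} Let $0<p<1$, put $q=p^s$, and take $C=\CC^*/q^{\ZZ}$ with coordinate $x$. An invertible holomorphic matrix $A(x)$ on $\CC^*$ defines a bundle on $C$, whose sections are the solutions of $f(qx)=A(x)f(x)$. Embed $C$ as a cubic by the line bundle of degree three with factor $q^{-3/2}x^{-3}$.

For $s=2$, we claim that $\Omega|_C$ is isomorphic to the bundle $\mc F$ with factor
$$A(x)=\sqrt{-1}\begin{pmatrix}0&p^5x^5\\ p^4x^4&0\end{pmatrix}.$$
Since $\det A=q^{9/2}x^9$, both bundles have determinant $\mc O_C(-3)$. By Atiyah \cite{At}, an indecomposable bundle of rank two and odd degree on an elliptic curve is determined by its determinant. So it suffices to check that both bundles are indecomposable.

If $\Omega|_C$ were decomposable, the globally generated bundle $(\Omega(1)|_C)^\vee$ of degree three would have a line bundle summand of degree at most one. Being globally generated, this summand would be trivial. But $H^0(\Omega(1)|_C)=0$ by the Euler sequence.

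For $\mc F$, put $x=z^2$ and encode $f=(f_0,f_1)$ by
$$\theta(z)=f_0(z^2)+zf_1(z^2).$$
The functional equation becomes $\theta(pz)=\sqrt{-1}\,p^5z^9\theta(z)$. Thus $\mc F$ is the direct image of a line bundle under the \'etale double cover $\CC^*/p^\ZZ\to C$. Its pull-back is a sum of two line bundles of equal degree, so $\mc F$ is semistable. As its degree is odd, it is indecomposable. This proves the claim.

For $s=1$ put $z=x$ and $\theta=f$. In both cases, the sections of $\mc E(t)|_C$ are now the holomorphic functions on $\CC^*$ satisfying
$$\theta(pz)=\zeta\,p^{\eta-k/2}z^{-k}\theta(z),\qquad
(k,\eta,\zeta)=\begin{cases}(3t,\,0,\,1)& s=1,\\ (6t-9,\,\frac12,\,\sqrt{-1})& s=2.\end{cases}$$
There are no nonzero solutions for $k<0$. The case $k=0$ occurs only for $s=1$, and gives the constants. For $k>0$, comparison of Laurent coefficients gives the basis
$$\theta_r(z)=\sum_{b\,\equiv\, r \bmod k}\zeta^{-(b-r)/k}\,p^{(b-\eta)^2/(2k)}z^b,\qquad 0\le r<k .$$
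Write $k_j=k_0-9sj$ for the value of $k$ at $t=d-3j$. We use these frames in Step 1, and regard $W$ and $\widetilde W$ as spaces of maps on $\CC^*\times\CC$.

\medskip
{\it Step 3: the limit $p\to0$.} Let $\tau$ be irrational. Let $\omega\in[-\frac12,\frac12]$ if $s=2$, and $\omega=0$ if $s=1$. Write each exponent as $b=si+\epsilon$ with $0\le\epsilon<s$, so that $z^b$ stands for the monomial $x^i$ in the component $f_\epsilon$.

Replace $z$ by $p^{-\tau}z$ and, if $s=2$, multiply the component $f_1$ by $p^\omega$. This does not change $h(W)$. Up to a factor independent of $b$, the coefficient of $z^b$ in $\theta_r$ becomes $\zeta^{-(b-r)/k}p^{w(b)}$, where
$$w(b)=\frac{(b-\eta-\tau k)^2}{2k}+\epsilon\,\omega .$$
When $s=2$, the number $k$ is odd and at least $3$. Hence in both cases
$$w(b\pm k)-w(b)=\pm(b-\eta-\tau k)+\frac k2+(-1)^\epsilon\omega .$$
The sum of these two differences is positive, so $w$ is strictly convex on each residue class modulo $k$. It follows that $b$ minimizes $w$ in its class if and only if
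\begin{equation}\label{eq_window}
|b-\eta-\tau k|\le \frac k2+(-1)^\epsilon\omega ,
\end{equation}
and that it is the only minimizer if and only if the inequality is strict.

Divide each $\theta_r$ by $p^{\min w}$ and let $p\to0$. Since $w$ grows quadratically, the series converges locally uniformly on $\CC^*$ to the sum of its minimizing terms. So $\widetilde W$ converges to a space $\widetilde W_0$ of the same dimension, with a basis of monomials $y^jz^b$ and binomials $y^j(\gamma z^b+\gamma'z^{b+k_j})$, where $\gamma\gamma'\ne0$.

\medskip
{\it Step 4: balancing the components.} A binomial with lower exponent $b$ occurs in row $j$ exactly when
$$(-1)^\epsilon\omega=\tau k_j+\eta-b-k_j/2 .$$
As $\tau$ is irrational, this never happens for rational $\omega$, and in particular never for $s=1$. The positive $k_j$ are distinct, so for the same reason a given $\omega$ satisfies this equation for at most one pair $(j,b)$.

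Let $s=2$. Only finitely many $\omega\in[-\frac12,\frac12]$ give a binomial. For the other values, let $D(\omega)$ be the number of basis monomials with $b$ even minus the number with $b$ odd. At $\omega=\frac12$, inequality \eqref{eq_window} has $(k+1)/2$ even and $(k-1)/2$ odd solutions. At $\omega=-\frac12$ these numbers are interchanged. Thus $D(-\frac12)<0<D(\frac12)$. When $\omega$ crosses an exceptional value, one term of the binomial replaces the other, and $D$ changes by $2$.

Hence $D$ either takes the value $0$ or jumps from $-1$ to $1$. We can therefore fix $\omega$ so that the basis of $\widetilde W_0$ consists of {\it equally many even and odd monomials, and at most one binomial}.

\medskip
{\it Step 5: conclusion.} If $W=\widetilde W$, we have shown that $H^0(\mc E(d))\rightsquigarrow\widetilde W_0$.

Otherwise $s=2$ and $3\mid d$, so all the $k_j$ are multiples of $9$. Along a suitable sequence $p\to0$, the space $W$ converges to the subspace of $\widetilde W_0$ obtained by replacing the row with $k_j=9$ by a hyperplane in it. Let $\CC^*$ act on $y^jz^b$ with weight $b+\epsilon k'$. Here $k'=0$ if there is no binomial. If there is one, in row $j'$, take $k'=\pm k_{j'}$ with the sign that makes it an eigenvector. This action rescales $x$ and $f_1$, so it preserves $h$. The nine basis vectors of the exceptional row have distinct weights modulo $9$. The limit of the hyperplane under the action is therefore spanned by eight of them.

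In all cases, $H^0(\mc E(d))$ degenerates to the span of our basis with at most one vector deleted. If a binomial remains, rescaling $f_1$ degenerates it to whichever of its two terms we wish. We choose the term so that the numbers of even and odd monomials differ by at most one.

With $b=si+\epsilon$ and $k=k_0-9sj$, condition \eqref{eq_window} takes the form \eqref{eq_triangle}, with $9(\frac12-\tau)$ in place of $\sigma$. It has no solutions if $k_j<0$, and if $k_j=0$ its only solution is $b=0$. This proves the lemma for irrational $\sigma$.

For rational $\sigma$, take a sequence of irrational numbers tending to $\sigma$. The resulting sets and their parameters $\beta,\ell$ stay bounded. Along a subsequence the sets are constant and the parameters converge, so the triangular sets involved are also $\sigma$-triangular.
\end{proof}

\section{Main Result}\label{sec_main}

\begin{theorem}\label{thm_main}
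Let $Z\subset\PP^2$ be the union of $n\ge36$ general points of multiplicity $m\ge1$, and let $N=nm(m+1)/2$. Then, for every $d\ge1$,
$$h^0(\mc I_Z(d))=\Big(\binom{d+2}2-N\Big)_+\qquad\text{and}\qquad
h^0(\Omega(d)\otimes\mc I_Z)=(d^2-1-2N)_+ .$$
\end{theorem}

The proof rests on three lemmas. The first describes the collisions that we use. Let $\mm=(x,y)\subset\CC[x,y]$.

\begin{lemma}\label{lem_coll}
For $b=2,3,4$, the following ideal defines a flat limit of unions of $b$ distinct points of multiplicity $m$:
\begin{align*}
J_b&=(x^iy^c:\ 4i+bc\ge 2bm)&& (b=2,3),\\
J_4(t)&=\mm^{2m+1}+(y-tx)^m\,\mm^m&& (t\in\CC\text{ arbitrary}).
\end{align*}
\end{lemma}

\begin{proof}
If a finite subscheme of $\CC^2$ is contracted to the origin by homotheties, its flat limit is defined by the ideal $J$ of top-degree forms of its equations. In our case $J$ has colength $bm(m+1)/2$.

For $b=2$, take the points $(0,0)$ and $(0,1)$. Then $J\supset(x,y^2)^m=J_2$, and the colengths agree.

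For $b=3$, take the vertices of a triangle with no horizontal side, and let $L_1,L_2,L_3$ be the equations of the sides. The products $L_iL_j$ with $i\ne j$ vanish at all three vertices, and their top forms generate $\mm^2$. The product $L_1L_2L_3$ vanishes doubly at the vertices, and its top form $g$ has a nonzero $x^3$-coefficient. So $J\supset g^e\mm^{2m-4e}$ for $0\le e\le m/2$. Now replace $y$ by $\delta y$ and let $\delta\to0$. The limit ideal contains
$$\sum_{0\le e\le m/2}x^{3e}\mm^{2m-4e}=J_3 .$$
The colength of $J_3$ is $\sum_{u=1}^{2m}\lceil 3u/4\rceil=3m(m+1)/2$, since the terms $u=2k-1$ and $u=2k$ add up to $3k$. Hence the limit is $J_3$.

For $b=4$, let $l=y-tx$ and $l'=l+\delta x$ with $\delta\neq0$, and take the four points $l=\pm1$, $l'=\pm1$. Then $J\supset(l^2,l'^2)^m$, and again the colengths agree. This ideal is the sum of $\mm^{2m+1}$ and the span of the forms $l^{2i}(2lx+\delta x^2)^{m-i}$, $0\le i\le m$. As $\delta\to0$, it tends to $J_4(t)$.
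\end{proof}

Thus four points become a point of multiplicity $2m$ together with $m$ conditions on the tangent cone. The next lemma says when such conditions can be made independent.

\begin{lemma}\label{lem_trans}
Let $U$ be a finite-dimensional vector space, and let $\varphi_1,\dots,\varphi_a:U\to\CC[T]$ be linear maps. For $K\subset\{1,\dots,a\}$ put $U_K=\bigcap_{k\in K}\ker\varphi_k$, with $U_\emptyset=U$. Suppose that
$$\dim U_K\le m(a-|K|)\quad\text{for every }K.$$
Then there are $t_1,\dots,t_a\in\CC$ such that the only $f\in U$ with $(T-t_k)^m\mid\varphi_k(f)$ for all $k$ is $f=0$.
\end{lemma}

\begin{proof}
We use induction on $a$. If $a=0$, then $U=0$. Let $a>0$. If $P\subset\CC[T]$ is a finite-dimensional subspace and $t$ is not a zero of its Wronskian, the multiples of $(T-t)^m$ in $P$ form a space of dimension $(\dim P-m)_+$. Choose $t_a$ with this property for all the spaces $\varphi_a(U_K)$, $K\subset\{1,\dots,a-1\}$. Let $U'\subset U$ be defined by $(T-t_a)^m\mid\varphi_a(f)$. For these $K$ we get
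$$\dim U'_K=\max\{\dim U_K-m,\ \dim U_{K\cup\{a\}}\}\le m(a-1-|K|).$$
So the induction hypothesis applies to $U'$.
\end{proof}

From now on $n\ge36$, and we put
$$\sigma=\tfrac32\sqrt n\ \ge 9,\qquad \rho=\frac n4=\frac{\sigma^2}9 .$$
Divide the $n$ points into $a$ groups of four, at most one group of two, and at most one group of three. This is possible for each residue of $n$ modulo $4$. For $0\le c\le2m$, let $\kappa_c$ be the sum over all groups of $\lceil b(2m-c)/4\rceil$, where $b$ is the size of the group. Then
\begin{equation}\label{eq_kappa}
a\ge\rho-\tfrac54,\qquad 0\le\kappa_c-\rho(2m-c)\le\tfrac54,\qquad \sum_{c=0}^{2m}\kappa_c=N-am .
\end{equation}
For the last equality, a group of size $b=2$ or $3$ contributes the colength of $J_b$, and a group of four contributes $m(2m+1)=2m(m+1)-m$.

For a finite set $S\subset\ZZ^2$ and $c\ge0$, let $\lambda_c(S)$ be the number of columns of $S$ with more than $c$ points.

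\begin{lemma}\label{lem_count}
Let $m\ge2$, and let $S$ be a $\sigma$-triangular set with $N+1$ elements. Then $\lambda_c=\lambda_c(S)$ satisfies
$$\lambda_c>\kappa_c\ \ (0\le c<2m),\qquad \lambda_c\le\kappa_c+a\ \ (0\le c\le 2m),\qquad \lambda_c=0\ \ (c>2m).$$
\end{lemma}

\begin{proof}
Let $\beta,\ell$ be as in \eqref{eq_triangle}; note that $\ell\ge0$. Put $\Phi(v)=\sum_{j\ge0}(v-9j)_+$. For $v\ge-9$, this is the piecewise linear function that agrees with $v(v+9)/18$ at the multiples of $9$. Hence
$$(v+\tfrac92)^2-\tfrac{81}4\ \le\ 18\,\Phi(v)\ \le\ (v+\tfrac92)^2 .$$
Counting $S$ by rows gives $\Phi(\ell-1)\le N+1\le\Phi(\ell+1)$. With $M=2m+1\ge5$ we have $18N=\sigma^2(M^2-1)$, and so
\begin{align*}
(\ell+\tfrac72)^2&\le\sigma^2(M^2-1)+18+\tfrac{81}4<\sigma^2M^2,\\
(\ell+\tfrac{11}2)^2&>\sigma^2(M^2-1)>\sigma^2(M-\tfrac19)^2 .
\end{align*}
Fix $c\ge0$, and put $u=2m-c$ and $v=\ell-\sigma c$. These inequalities become
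\begin{equation}\label{eq_v}
\sigma(u+\tfrac89)-\tfrac{11}2\ <\ v\ <\ \sigma(u+1)-\tfrac72 .
\end{equation}

For $0\le j\le v/9$, let $B_j$ be the closed interval of length $v-9j$ with left endpoint $\beta+\sigma(j+c)$. If column $i$ has more than $c$ points and $(i,j)$ is the lowest one, then $i\in B_j$ by \eqref{eq_triangle}. Conversely, if the integer $i$ is interior to $B_j$, then $(i,j),\dots,(i,j+c)$ all lie in $S$, because $\sigma\ge9$.

{\it Upper bounds.} If $c>2m$, then $v<0$ by \eqref{eq_v}, and so $\lambda_c=0$. If $c\le2m$, then $v>0$, and all the $B_j$ lie in an interval of length $v+(\sigma-9)v/9=\sigma v/9$. By \eqref{eq_v} and \eqref{eq_kappa},
$$\lambda_c\le\frac{\sigma v}9+1<\rho(u+1)-\frac52<\kappa_c+a .$$

{\it Lower bound.} Let $c<2m$. Then $v>\sigma$ by \eqref{eq_v}. By \eqref{eq_kappa}, it suffices to prove $\lambda_c>\rho u+\frac32$. Let $j_0$ be the least $j$ with $v-9j\le\sigma$. The interiors of $B_0,\dots,B_{j_0}$ overlap consecutively. Since $j_0\ge(v-\sigma)/9$, their union is an open interval of length
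$$v+(\sigma-9)j_0\ge \frac{\sigma v}9-\rho+\sigma .$$
An open interval of length $L$ contains at least $L-1$ integers. So \eqref{eq_v} gives
$$\lambda_c-\rho u>\frac{7\sigma}{18}-\frac{\sigma^2}{81}-1 .$$
The right side is concave in $\sigma$, and is at least $\frac32$ at $\sigma=9$ and at $\sigma=21$. This settles the case $\sigma\le21$.

For $\sigma\ge21$ we also use the remaining $B_j$. The union of the interiors of all the $B_j$ has fewer than $\sigma/9+1$ components. Its length is
$$\sum_{j\ge0}\min\{\sigma,(v-9j)_+\}=\Phi(v)-\Phi(v-\sigma)\ge\int_{v-\sigma}^v\frac w9\,dw=\frac{\sigma v}9-\frac\rho2 .$$
By \eqref{eq_v} again,
$$\lambda_c-\rho u>\frac{7\sigma^2}{162}-\frac{13\sigma}{18}-1 .$$
The right side equals $26/9$ at $\sigma=21$ and increases from there on.
\end{proof}

\begin{prop}\label{prop_mono}
If $S'$ is obtained from a $\sigma$-triangular set $S$ by deleting at most one point, then $\spn{S'}$ has maximal rank.
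\end{prop}

\begin{proof}
For $m=1$ every space of scalar functions has maximal rank, so let $m\ge2$.

A nonempty triangular set stays triangular when we remove a point at which $i-(\sigma-9)j$ is largest. Any triangular set stays triangular when we add, among the missing points with $j\ge0$ and $i-\beta>\sigma j$, one at which this function is smallest. Hence $S$ contains, or is contained in, a $\sigma$-triangular set $S^+$ with $N+1$ elements. It follows that $S'$ contains, or is contained in, a subset $Q\subset S^+$ with $N$ elements. So it suffices to prove $h(\spn Q)=0$.

Put $\lambda_c=\lambda_c(Q)$. Removing a point lowers each of these numbers by at most one. By Lemma \ref{lem_count}, we have $\lambda_c=0$ for $c>2m$, and
$$0\le\nu_c:=\lambda_c-\kappa_c\le a\qquad(0\le c\le2m).$$
Moreover $\sum\nu_c=am$, by \eqref{eq_kappa}.

By the Vandermonde determinant, the span of $e$ distinct powers of $y$ has vanishing orders $0,\dots,e-1$ at $y=1$. If we substitute $1+\delta y$ for $y$ and let $\delta\to0$, this span tends to the space of polynomials of degree less than $e$. Applied to the columns of $Q$, this degenerates $\spn Q$ to a space of monomials whose row $c$ has $\lambda_c$ elements. The same operation in $x$ then gives
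$$\spn Q\rightsquigarrow V:=\Big\{\sum_{c=0}^{2m}f_c(x)\,y^c:\ f_c\in\CC[x],\ \deg f_c<\lambda_c\Big\}.$$

Now let the groups of points collide as in Lemma \ref{lem_coll}, at distinct points of the line $y=0$. Suppose that the groups of four collide at $(\xi_k,0)$ with parameters $t_k$, for $1\le k\le a$. By semicontinuity, it is enough to choose the $t_k$ so that no nonzero element of $V$ vanishes on the limit scheme.

A group of size $b$ at $(\xi,0)$ requires each $f_c$ to vanish at $\xi$ to order $\lceil b(2m-c)/4\rceil$. Let $U\subset V$ be the subspace defined by all these requirements. Its elements have $f_c=F_c\,g_c$, where $F_c$ is a fixed polynomial of degree $\kappa_c$ and $\deg g_c<\nu_c$. For $f\in U$, the part of degree $2m$ of the Taylor expansion at $(\xi_k,0)$ is
$$\sum_c\gamma_{k,c}\,g_c(\xi_k)\,(x-\xi_k)^{2m-c}y^c ,$$
with nonzero constants $\gamma_{k,c}$. The remaining conditions say that $(T-t_k)^m$ divides
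$$\varphi_k(f):=\sum_c\gamma_{k,c}\,g_c(\xi_k)\,T^c .$$
We have $\varphi_k(f)=0$ if and only if all the $g_c$ vanish at $\xi_k$. Since $0\le\nu_c\le a$, every $K\subset\{1,\dots,a\}$ satisfies
$$\dim U_K=\sum_c(\nu_c-|K|)_+\le\sum_c\nu_c\Big(1-\frac{|K|}a\Big)=m(a-|K|).$$
Lemma \ref{lem_trans} now provides the required $t_k$.
\end{proof}

\begin{proof}[Proof of the theorem]
The first formula follows from Lemma \ref{lem_constr}(i) and Proposition \ref{prop_mono}. For the second, let $S_0,S_1$ be as in Lemma \ref{lem_constr}(ii), so that $|S_0|+|S_1|=h^0(\Omega(d))=d^2-1$. A general configuration computes $h$ for both summands at once. Hence Proposition \ref{prop_mono} gives
$$h^0(\Omega(d)\otimes\mc I_Z)\le(|S_0|-N)_++(|S_1|-N)_+ .$$
The integers $|S_0|-N$ and $|S_1|-N$ differ by at most one, so they cannot have strictly opposite signs. The right side therefore equals $(d^2-1-2N)_+$. The reverse inequality holds because $Z$ imposes at most $2N$ conditions.
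\end{proof}

\section{Applications}\label{sec_app}

Define integers $\alpha$ and $e$ by
$$N=\binom{\alpha+1}2+e,\qquad 0\le e\le\alpha .$$

\begin{cor}\label{cor_res}
For $n\ge36$ and every $m\ge1$, the ideal $I$ of $n$ general points of multiplicity $m$ has the minimal free resolution
$$0\longrightarrow
\begin{matrix}R(-\alpha-2)^{e}\\ \oplus\\ R(-\alpha-1)^{(\alpha-2e)_+}\end{matrix}
\longrightarrow
\begin{matrix}R(-\alpha-1)^{(2e-\alpha)_+}\\ \oplus\\ R(-\alpha)^{\alpha+1-e}\end{matrix}
\longrightarrow I\longrightarrow0 .$$
In particular, both parts of the conjecture hold for $n\ge36$.
\end{cor}

\begin{proof}
By Theorem \ref{thm_main}, we have $I_d=0$ for $d<\alpha$, and
$$\dim I_\alpha=\alpha+1-e,\qquad \dim I_{\alpha+1}=2\alpha+3-e,\qquad H^1(\mc I_Z(\alpha))=0 .$$
So $I$ is $(\alpha+1)$-regular. As $R/I$ is Cohen--Macaulay of codimension two, the resolution of $I$ has length one. The generators lie in degrees $\alpha$ and $\alpha+1$, and the relations in degrees $\alpha+1$ and $\alpha+2$.

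By \eqref{eq_euler} and Theorem \ref{thm_main}, the kernel of $I_\alpha\otimes R_1\to I_{\alpha+1}$ has dimension
$$(\alpha^2+2\alpha-2N)_+=(\alpha-2e)_+ .$$
Its cokernel then has dimension $(2e-\alpha)_+$. These are the numbers of relations and of generators in degree $\alpha+1$. The remaining Betti number is determined by the fact that $I$ has rank one. Finally, the multiplication map has zero source for $d<\alpha$ and is surjective for $d>\alpha$.
\end{proof}

These are the graded Betti numbers of $N$ general simple points (\cite{GM}).

\begin{example}
Let $(n,m)=(37,100)$. Then $N=186850$, $\alpha=610$ and $e=495$. The ideal $I$ is minimally generated by $116$ forms of degree $610$ and $380$ forms of degree $611$. There are $495$ relations, all of degree $612$. For comparison, with all the points specialized to the cubic, the theorem of \cite{Pe} allows $\mu\le134$ in degree $610$, and $\mu=134$ gives $\dim I_{610}\le 21945$.
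\end{example}

\begin{example}
Add to $Z$ any number of general simple points, and increase $N$ by that number. A general simple point imposes one condition on any nonzero space of scalar functions, so the conclusion of Proposition \ref{prop_mono} persists. The degenerations of Lemma \ref{lem_constr} do not depend on the multiplicities. Hence Theorem \ref{thm_main} and Corollary \ref{cor_res} also hold for these schemes.
\end{example}

\begin{example}\label{ex_limit}
Let $10\le n\le35$ and let $m$ be large. The critical degree $d$ is about $m\sqrt n$, so the triangles of Lemma \ref{lem_constr} have about $m\sqrt n/3<2m$ rows. A collision of four points produces a point of multiplicity $2m$, and such a point cannot impose independent conditions on a space with fewer than $2m$ rows. Our argument therefore does not reach these values of $n$.
\end{example}

\end{document}
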